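# Good filtration subgroups and semistable principal bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\rho:H\to G$ be a homomorphism of connected semisimple groups over an algebraically closed field of characteristic $p>0$. We prove that extension of structure group along $\rho$ preserves semistability of principal bundles if and only if restriction along $\rho$ preserves good filtrations. There is no hypothesis on $p$. Both properties are equivalent to the rationality of Kempf's instability parabolics on the flag varieties of $G$, and to a condition on the $p$-nilpotent elements of $\operatorname{Lie}(H)$. In good characteristic this condition says that $\rho$ carries optimal $\mathrm{SL}_2$-homomorphisms to optimal ones. In particular, the low height bound of Ilangovan, Mehta and Parameswaran is necessary when $p$ is at least the Coxeter number of $H$, and we find what replaces it for smaller $p$.

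**Contents.** 1. Introduction. 2. Preliminaries. 3. Balanced varieties. 4. Main results.

## 1. Introduction

Fix an algebraically closed field $k$ of characteristic $p>0$ and a homomorphism $\rho:H\to G$ of connected semisimple groups over $k$. We compare two properties which $\rho$ would have automatically in characteristic $0$.

The first concerns modules. We say that $\rho$ *preserves good filtrations* if each $G$-module with a good filtration also has one as an $H$-module. When $\rho$ is an inclusion, $H$ is then called a *good filtration subgroup*, and $(G,H)$ a *Donkin pair*. The basic examples, Levi subgroups and diagonals, are due to Donkin [Do] and Mathieu [Ma]. Brundan [Br] and van der Kallen [vdK] treated centralizers of graph automorphisms and, for $p>2$, of involutions. Hague and McNinch [HM] treated the optimal $\mathrm{SL}_2$-subgroups of classical groups. Under further restrictions on $p$ they also treated optimal $\mathrm{SL}_2$-subgroups of other groups, and subsystem subgroups. More families appear in [AH] and [FS, §VIII.5].

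The second concerns bundles. We say that $\rho$ *preserves semistability* if $E\times^HG$ is semistable whenever $E$ is a semistable principal $H$-bundle. Ramanan and Ramanathan [RR] proved this in characteristic $0$. They also located the difficulty in characteristic $p$: Kempf's instability parabolic need not be defined over the imperfect function field of the base. Ilangovan, Mehta and Parameswaran [IMP] showed that $H\to\mathrm{SL}(V)$ preserves semistability when $V$ has *low height*, that is, height less than $p$. For a faithful module this forces $p$ to be at least the Coxeter number of $H$. Low height is also the hypothesis in the extensions to Higgs bundles [BP] and to normal varieties [JLR]. Without it, one has bounds on the instability of the associated bundle and on the field of definition of the parabolic [CH], [GM]. To our knowledge, no necessary and sufficient condition was known, even for $G=\mathrm{SL}(V)$.

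Our main result, Theorem 4.2.1, is that **the two properties coincide, for every $\rho$ and every $p$**. The theorem also reduces both to a test on the elements $v\in\operatorname{Lie}(H)$ with $v^{[p]}=0$. When the test fails, we construct a semistable $H$-bundle on a plane curve whose associated $G$-bundle is unstable.

The main step is a theorem on an arbitrary projective $H$-variety, Theorem 4.1.1. It says that the homogeneous coordinate ring has finite good filtration dimension exactly when all instability parabolics are defined over the fields of definition of their points.

In §2 we collect preliminaries and prove a lemma on tensor powers. In §3 we introduce *balanced* varieties and relate them to rationality, to bundles and to cohomology. The main theorems are in §4. In §4.3 we make them explicit in good characteristic, using optimal $\mathrm{SL}_2$-homomorphisms.

## 2. Preliminaries

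### 2.1. Good filtrations

Choose a maximal torus and a Borel subgroup $T\subset B\subset H$, and take the roots of $B$ to be positive. Put $\mathfrak h=\operatorname{Lie}(H)$. For a dominant weight $\nu$, let $\Delta(\nu)$ be the Weyl module. The duals $\Delta(\nu)^*=\operatorname{ind}_B^Hk_{-\nu}$ are the *induced modules*, and a *good filtration* is one whose layers are induced modules. By Kempf's vanishing theorem,
$$\operatorname{Ext}^i_H(\Delta(\nu),M)=H^i(H,\Delta(\nu)^*\otimes M)=H^i(B,k_{-\nu}\otimes M).$$
The *good filtration dimension* $\operatorname{gfd}M\in\mathbf Z_{\ge0}\cup\{\infty\}$ is the least $d$ such that these groups vanish for all $i>d$ and all dominant $\nu$.

We use the following facts from [Ja, II.4]. A module of countable dimension has a good filtration if and only if $\operatorname{gfd}M=0$. Tensor products of modules with good filtrations have good filtrations. The coordinate algebra of a connected reductive group has a good filtration.

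Write $\mathbf P(V)$ for the space of lines in $V$. We often identify a point of $\mathbf P(V)$ with a vector spanning it. Let $Y_\nu\subset\mathbf P(\Delta(\nu))$ be the orbit of the highest weight line. Its scheme-theoretic stabilizers are smooth parabolic subgroups, and its homogeneous coordinate ring is $\bigoplus_n\Delta(n\nu)^*$; see [Ja, II.8.5, II.14.20]. The sum of all the induced modules is the finitely generated algebra $k[H/R_uB]$.

**(2.1.1)** (Touzé and van der Kallen [TvdK]). *If $H$ acts rationally on a finitely generated commutative $k$-algebra $A$, then $H^*(H,A)$ is a finitely generated $k$-algebra.*

### 2.2. Optimal cocharacters

Fix a rational, positive definite, Weyl group invariant inner product on $X_*(T)\otimes\mathbf Q$, and transport it to the other maximal tori. Cocharacters may be rational unless we call them integral. A cocharacter $\delta$ determines a parabolic subgroup $P(\delta)=L(\delta)U(\delta)$, where $L(\delta)$ is its centralizer and $U(\delta)$ has positive weights.

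The $P(\delta)$-conjugates of $\delta$ form its *class*. Each maximal torus of $P(\delta)$ contains exactly one member of the class. Hence any two classes have representatives in a common torus, and their inner product is well defined.

Let $V$ be a finite dimensional $H$-module and $0\ne y\in V$. Write $\mu(y,\delta)$ for the least $\delta$-weight occurring in $y$, and $y_\delta$ for the component of that weight. The number $\mu(y,\delta)$ depends only on the class of $\delta$. On a maximal torus, $\mu(y,\cdot)$ is the minimum of the linear forms in the weight polytope of $y$. Up to conjugacy, only finitely many polytopes occur.

We need the theory of Kempf [Ke], Hesselink [He] and Ness [Ne] in the following form.

**(2.2.1)** *There is a unique class $\lambda=\lambda_y$ such that*
$$\mu(y,\lambda)=|\lambda|^2\qquad\text{and}\qquad\mu(y,\delta)\le(\lambda,\delta)\quad\text{for all }\delta .$$
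*It is the unique maximizer of $\mu(y,\delta)-\frac12|\delta|^2$. Moreover:*

(a) *If a torus fixes the line $ky$, then some representative of $\lambda_y$ commutes with it.*

(b) *If $y$ is a $\delta$-weight vector of weight $c$, then $(\lambda_y,\delta)=c$.*

(c) *$\lambda_{y_\lambda}=\lambda$.*

*Proof.* On a maximal torus, the maximum is attained at the point of the weight polytope nearest to $0$. So a global maximizer $\lambda$ exists. Rescaling $\lambda$ gives the equality. For $\delta$ in a common torus with $\lambda$, we have $\mu(y,\lambda+\epsilon\delta)\ge\mu(y,\lambda)+\epsilon\mu(y,\delta)$ for $\epsilon>0$, and letting $\epsilon\to0$ gives the inequality. Conversely, the inequality implies
$$\mu(y,\delta)-\tfrac12|\delta|^2\le\tfrac12|\lambda|^2-\tfrac12|\lambda-\delta|^2,$$
which proves both uniqueness statements.

A torus fixing $ky$ lies in $P(\lambda)$ by uniqueness, and (a) follows. For (b), choose $\lambda$ commuting with $\delta$ and apply the inequality to $\pm\delta$.

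For (c), choose $\lambda'=\lambda_{y_\lambda}$ commuting with $\lambda$. For small $\epsilon>0$ we have $\mu(y,\lambda+\epsilon\lambda')=|\lambda|^2+\epsilon|\lambda'|^2$, so $|\lambda'|^2\le(\lambda,\lambda')$. Also $|\lambda|^2=(\lambda',\lambda)$ by (b). Thus $\lambda'=\lambda$. ∎

The *instability parabolic* of $y$ is $P(\lambda_y)$. We also use the Hilbert–Mumford criterion, valid for any reductive group: $\mu(y,\delta)\le0$ for all $\delta$ if and only if some homogeneous invariant of positive degree is nonzero at $y$.

If $y\in Y_\nu$, then $P(\lambda_y)$ is the stabilizer of $y$, and $\mu(y,\delta)=(\lambda_y,\delta)$ for all $\delta$. To see this, compute in a maximal torus which fixes $y$ and contains a representative of $\delta$.

**Definition 2.2.2.** An *optimal pair* $(v,\gamma)$ consists of an element $0\ne v\in\mathfrak h$ with $v^{[p]}=0$ and an integral cocharacter $\gamma$, subject to two conditions:

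- $v$ is a $\gamma$-weight vector of some weight $m>0$;
- the class of $\gamma$ is a positive multiple of $\lambda_v$, taken in the adjoint module.

### 2.3. Principal bundles

Let $E$ be a principal $H$-bundle on a smooth polarized projective variety $X$. Let $Y\subset\mathbf P(V)$ be a closed $H$-stable subvariety. A *$Y$-line* is a line subbundle of the associated bundle $V(E)$ whose generic fibre lies in $Y$. It need only be defined on an open set whose complement has codimension at least $2$.

The $Y_\nu$-lines are the line bundles $E_P(\nu)$ attached to reductions $E_P$ of $E$ to the stabilizer $P$ of the highest weight line. So Ramanathan's definition reads as follows: $E$ is *semistable* if every $Y_\nu$-line has degree at most $0$, for every dominant $\nu$. A Higgs bundle $(E,\theta)$ is semistable if this holds for the $\theta$-stable $Y_\nu$-lines.

### 2.4. Tensor powers

The next statement turns a uniform bound into a vanishing theorem. Its proof adapts Coulembier's description of tensor ideals [Co] and the construction of modified traces in [GKP].

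**(2.4.1)** *Let $M$ be a finite dimensional $H$-module. If $\operatorname{gfd}(M^{\otimes n})$ is bounded independently of $n$, then $M$ has a good filtration.*

*Proof.* Let $\mathcal T$ be the category of tilting modules [Ja, II.E]. It is a rigid symmetric tensor category with the Krull–Schmidt property. It has a contravariant duality $\tau$ which respects tensor products and fixes each object up to isomorphism.

We may assume $M\ne0$. Since $K^b(\mathcal T)$ is the bounded derived category of finite dimensional modules, we can represent $M$ by a bounded complex $C$ of tilting modules. Choose $C$ with top degree $d$ as small as possible. If $Q$ has a Weyl filtration, then $\operatorname{Ext}^i_H(Q,M)=H^i\operatorname{Hom}_H(Q,C)$. So it suffices to rule out $d>0$.

Suppose $d>0$. The last differential of $C$ is not a split epimorphism. Composing it with the projection onto a suitable indecomposable summand $S$ of $C^d$, we get a map $f:X\to S$ which is not a split epimorphism.

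For large $n$ we have $\operatorname{Ext}^{nd}_H((C^d)^{\otimes n},M^{\otimes n})=0$. Then the last differential of $C^{\otimes n}$ is a split epimorphism, and hence so is
$$f_n=\sum_i 1^{\otimes(i-1)}\otimes f\otimes1^{\otimes(n-i)}:\ \bigoplus_iS^{\otimes(i-1)}\otimes X\otimes S^{\otimes(n-i)}\longrightarrow S^{\otimes n}.$$
We show that this is impossible.

Let $J$ consist of the morphisms $g$ of $\mathcal T$ such that no composite $b\circ(g\otimes1_Z)\circ a:S\to S$ is invertible. As $\operatorname{End}(S)$ is local, $J$ is a tensor ideal. It is $\tau$-stable and does not contain $1_S$. We work in $\mathcal T/J$ from now on; there $f$ is still not a split epimorphism. Since $S$ is a summand of $S\otimes S^*\otimes S$, a tensor product of nonzero morphisms of $\mathcal T/J$ is nonzero.

Let $e:S\otimes S^*\to k$ be evaluation, and let $g:W\to k$ be any nonzero morphism. Writing $1_S=b(g\otimes1_Z)a=(g\otimes1_S)(1_W\otimes b)a$, we obtain a section $s$ of $g\otimes1_S$. Then $e=g(1_W\otimes e)(s\otimes1_{S^*})$, so $e$ factors through $g$.

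Choose an indecomposable summand $P$ of $S\otimes S^*$ on which $e$ restricts to a nonzero map $\varepsilon:P\to k$. Then $\varepsilon$ factors through every nonzero morphism to $k$, and $e$ factors through $\varepsilon$.

Now let $Z=W\otimes S^*$. Every morphism $Z\to k$ factors through $e$, so it has the form $\varepsilon r$. If $\varepsilon r\ne0$, then $\varepsilon=\varepsilon rs$ for some $s$. In that case $rs$ is not nilpotent, so $r$ is a split epimorphism. This gives the first isomorphism below, and $\tau$ gives the second:
$$\operatorname{Hom}(Z,k)\simeq\operatorname{Hom}(Z,P)/\mathrm{rad},\qquad \operatorname{Hom}(k,Z)\simeq\operatorname{Hom}(P,Z)/\mathrm{rad}.$$
Composition into $\operatorname{End}(P)/\mathrm{rad}=k$ pairs these spaces perfectly, and naturally in $Z$.

Apply this naturality to $f\otimes1_{S^*}$. It shows that $f_*:\operatorname{Hom}(S,X)\to\operatorname{End}(S)$ is the transpose of $f^*:\operatorname{End}(S)\to\operatorname{Hom}(X,S)$. The first map is not surjective, so $\varphi f=0$ for some $\varphi\ne0$. Then $\varphi^{\otimes n}\ne0$ and $\varphi^{\otimes n}f_n=0$. Thus $f_n$ is not a split epimorphism. ∎

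## 3. Balanced varieties

Throughout this section, $Y\subset\mathbf P(V)$ is a closed $H$-stable subvariety with homogeneous coordinate ring $R$.

### 3.1. The condition

**Definition 3.1.1.** The variety $Y$ is *balanced* if, for each optimal pair $(v,\gamma)$, every $\gamma$-weight vector $y\in Y$ with $vy=0$ has weight at least $0$.

For fixed $\gamma$ and fixed weights, the pairs $(v,y)$ violating this condition form a constructible set defined over $k$. So the condition persists over every algebraically closed extension of $k$.

By a *$p$-element* we mean either an element $0\neq v\in\mathfrak h$ with $v^{[p]}=0$, or an element $u-1$ with $u\in H$ of order $p$. A $p$-element $a$ acts on every $H$-module. We define $\mu(a,\delta)$ and $\lambda_a$ using the conjugation action on $\operatorname{End}(V_0)$, for a fixed closed embedding $H\subset\mathrm{GL}(V_0)$. Thus $\mu(a,\delta)>0$ means that $v\in\operatorname{Lie}U(\delta)$, respectively $u\in U(\delta)$.

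**(3.1.2)** *Let $Y$ be balanced, and let $a$ be a $p$-element with $\lambda_a\neq0$. If $y\in Y$ and $ay=0$, then $\mu(y,\lambda_a)\ge0$.*

*Proof.* Let $\gamma$ be an integral positive multiple of $\lambda_a$, and put $m=\mu(a,\gamma)>0$. The leading term $v=a_\gamma$ lies in $\mathfrak h$, and on every module $a-v$ raises $\gamma$-weights by more than $m$. For $a=u-1$, one sees this by writing $u\in U(\gamma)$ as a product of root elements.

Taking leading terms in $a^p=0$ and $ay=0$ gives $v^{[p]}=0$ and $vy_\gamma=0$. The pair $(v,\gamma)$ is optimal by (2.2.1)(c). Since $y_\gamma\in Y$, its weight is at least $0$. ∎

**(3.1.3)** *Each $Y_\nu$ is balanced. If $Y$ and $Y'$ are balanced, then so is $Y\times Y'$, embedded by $(y,y')\mapsto y^{\otimes a}\otimes y'^{\otimes b}$ with $a,b>0$.*

*Proof.* If $v$ kills $y\in Y_\nu$, then $v\in\operatorname{Lie}P(\lambda_y)$. Hence
$$\mu(y,\lambda_v)=(\lambda_v,\lambda_y)\ge\mu(v,\lambda_y)\ge0.$$
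For the product, the embedding is a closed immersion. So a nilpotent $v$ which kills $y^{\otimes a}\otimes y'^{\otimes b}$ fixes the points $y$ and $y'$, and therefore kills both vectors. ∎

### 3.2. Rationality of the instability parabolic

The tangent space computation below is the usual test for a Kempf stratum to be embedded; compare [HL].

**(3.2.1)** *Let $Y$ be balanced, let $K\supset k$ be a field, and let $y\in Y(K)$. Then $P(\lambda_y)$ is defined over $K$, and it contains the scheme-theoretic stabilizer of $y$.*

*Proof.* Choose a cocharacter $\lambda$ of $T$ conjugate to $\lambda_y$ over $\overline K$. Put $P=P(\lambda)$ and $m=|\lambda|^2$, and let $V_{\ge m}$ be the sum of the $\lambda$-weight spaces of weight at least $m$. Consider the closed $K$-subscheme
$$F=\{gP: g^{-1}y\in V_{\ge m}\}\subset (H/P)_K .$$
By (2.2.1), $F$ has exactly one $\overline K$-point, and this point corresponds to $P(\lambda_y)$. The stabilizer of $y$ preserves $F$. So both assertions follow once we show that the tangent space of $F_{\overline K}$ is zero.

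Working over $\overline K$, we may assume $\lambda=\lambda_y$. A tangent vector is an element $w\in\operatorname{Lie}U(-\lambda)$ with $wy\in V_{\ge m}$. Suppose $w\ne0$. Then $w_\lambda y_\lambda=0$, since this is a component of $wy$ of weight less than $m$.

Let $v$ be the last nonzero term of the sequence $w_\lambda,w_\lambda^{[p]},w_\lambda^{[p]^2},\dots$. It is a $p$-element which kills $y_\lambda$ and has some $\lambda$-weight $c<0$. By (3.1.2) and (2.2.1),
$$0\le\mu(y_\lambda,\lambda_v)\le(\lambda,\lambda_v)=c<0 ,$$
a contradiction. ∎

The next argument is that of Ramanan and Ramanathan [RR].

**(3.2.2)** *Suppose that $P(\lambda_y)$ is defined over $K$ for every field $K\supset k$ and every $y\in Y(K)$. If $E$ is semistable, then every $Y$-line has degree at most $0$. If $Y$ is balanced, the same holds for the $\theta$-stable $Y$-lines of a semistable Higgs bundle $(E,\theta)$.*

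*Proof.* Let $\mathcal L$ be a $Y$-line. Trivialize $E$ over a separable closure $K$ of $k(X)$, so that $\mathcal L$ gives a point $y\in Y(K)$. Let $\lambda$ be the dominant cocharacter of $T$ conjugate to $\lambda_y$, and put $P=P(\lambda)$ and $m=|\lambda|^2$.

The instability parabolic is defined over $K$, and it is Galois invariant by uniqueness. So it gives a reduction $E_P$ outside a set of codimension at least $2$, with $\mathcal L\subset V_{\ge m}(E_P)$. We may choose the trivialization so that $\lambda_y=\lambda$.

Put $\chi=(\lambda,\cdot)$. By (2.2.1), $\mu(y_\lambda,\delta)\le\chi(\delta)$ for every cocharacter $\delta$ of $L(\lambda)$. Take $N>0$ such that $N\chi$ is a character, and apply the Hilbert–Mumford criterion for $L(\lambda)$ to $y_\lambda^{\otimes N}\otimes k_{-N\chi}$. We obtain a homogeneous polynomial $f$ of degree $d>0$ on $V_m=V_{\ge m}/V_{>m}$ such that
$$f(y_\lambda)\ne0,\qquad f(gx)=(d\chi)(g)f(x)\quad(g\in L(\lambda)).$$
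We may take $f$ defined over $k$, since such polynomials span the space of semi-invariants over $\overline K$. Then $f$ gives a nonzero map $\mathcal L^d\to E_P(d\chi)$. Hence $d\deg\mathcal L\le\deg E_P(d\chi)\le0$.

In the Higgs case, the components of $\theta$ lie in the Lie algebra of the stabilizer of $y$. By (3.2.1) they lie in $\operatorname{Lie}P$, so $E_P(d\chi)$ is $\theta$-stable. ∎

### 3.3. Bundles on Tango curves

Let $(v,\gamma)$ be an optimal pair of weight $m$. It defines a homomorphism
$$\Gamma=\alpha_p\rtimes\mathbf G_m\longrightarrow H,\qquad t\epsilon t^{-1}=t^m\epsilon ,$$
in which $\mathbf G_m$ maps by $\gamma$ and a generator of $\operatorname{Lie}\alpha_p$ maps to $v$. We construct a $\Gamma$-torsor on one of the curves of Tango [Ta] and Raynaud [Ra].

Put $d=4pm$, and let $C$ be the smooth projective plane curve $x^{d-1}=z^d-z$. It has one point $\infty$ at infinity, and $dx$ has no zeros or poles elsewhere. Hence
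$$\operatorname{div}(dx)=d(d-3)\,\infty=pmD,\qquad D=4(d-3)\,\infty .$$
Put $M=\mathcal O_C(-D)$ and $K=k(C)$. Let $C'$ be the normalization of $C$ in $K'=K^{1/p}=K(\xi)$, where $\xi^p=x$.

Near each point of $C$ we can write
$$\xi=a+sw,\qquad a\in K,\quad s\text{ a local generator of }M^m,\quad\mathcal O_{C'}=\mathcal O_C[w].$$
Away from $\infty$, take $w=\xi$. At $\infty$, choose a uniformizer $\pi$ and write $x=\sum_{i<p}b_i^p\pi^i$ with $b_i\in K$. The nonzero terms of $dx$ have distinct orders modulo $p$. Therefore $\operatorname{ord}b_1=m\deg D$, and $\operatorname{ord}b_i\ge\operatorname{ord}b_1$ for $i\ge2$. Take $a=b_0$ and $s=b_1$; then $w$ is a uniformizer on $C'$.

Let $\mathcal P\to C'$ be the pullback of the $\mathbf G_m$-torsor of generators $\ell$ of $M$. Let $\epsilon\in\alpha_p$ act by fixing $\ell$ and sending $\xi$ to $\xi+\epsilon\ell^m$. Locally this translates $w$ by $\epsilon$ times a unit. So $\mathcal P\to C$ is a right $\Gamma$-torsor. Set
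$$E(v,\gamma)=\mathcal P\times^\Gamma H .$$

**(3.3.1)** *The bundle $E=E(v,\gamma)$ is semistable. If $Y$ contains a vector of negative $\gamma$-weight which is killed by $v$, then $V(E)$ has a $Y$-line of positive degree.*

*Proof.* A vector of weight $i$ killed by $v$ spans a $\Gamma$-stable line, and this gives a line subbundle isomorphic to $M^i$. As $\deg M<0$, the second assertion follows.

For the first, by (3.1.3) it suffices to show that a $Y$-line $\mathcal L$ has degree at most $0$ whenever $Y$ is balanced. Write $V=\bigoplus V_i$ for the $\gamma$-weight decomposition. The pullback of $V(E)$ to $C'$ is $\bigoplus V_i\otimes M'^{\,i}$, where $M'$ is the pullback of $M$.

Sections of $V(E)$ are $\Gamma$-equivariant maps $\mathcal P\to V$. Fix a nonzero rational section $\ell$ of $M$. A nonzero rational section of $\mathcal L$ then becomes a vector $y=\sum y_i\in V\otimes K'$, lying in $Y$, with
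$$\ell^m\,\partial y/\partial\xi=-vy .$$
Let $j$ be the largest index with $y_j\ne0$. The component of weight $j+m$ of this equation is $vy_j=0$. The vector $y_j$ lies in $Y$, being a limit of $y$ under $\gamma$. So $j\ge0$.

Finally, the pullback of $\mathcal L$ maps nontrivially to $V_j\otimes M'^{\,j}$. Hence $\deg\mathcal L\le j\deg M\le0$. ∎

### 3.4. Rings of finite good filtration dimension

The proof of the next statement uses good filtrations to recover part of the local structure theorem of Brion, Luna and Vust [BLV].

**(3.4.1)** *If $\operatorname{gfd}R<\infty$, then $Y$ is balanced.*

*Proof.* Suppose that $(v,\gamma)$ is an optimal pair and that $v$ kills a vector $y\in Y$ of negative $\gamma$-weight. Put $\lambda=\lambda_y$. By (2.2.1)(b), $(\lambda,\gamma)<0$, and so
$$\mu(v,\lambda)\le(\lambda_v,\lambda)<0 .$$
Thus $v_\lambda$ lies in the Lie algebra of $U=U(-\lambda)$. It kills $y_\lambda$, and its $p$-th power is zero. Hence a subgroup $\alpha_p\subset U$ fixes the vector $y_\lambda$.

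Put $Q=P(-\lambda)$ and $L=L(\lambda)$. We may assume that $T\subset L$ and $B\subset Q$. Choose $N>0$ such that $\psi=-N(\lambda,\cdot)$ is a character. It is dominant, it vanishes on the coroots of $L$, and it is positive on the other simple coroots.

Let $e\in\Delta(\psi)$ be a highest weight vector, and put $x=y_\lambda^{\otimes N}\otimes e$. Then $\lambda$ fixes $x$. For $\delta$ commuting with $\lambda$ we have
$$\mu(x,\delta)=N\mu(y_\lambda,\delta)-N(\lambda,\delta)\le0 .$$
By (2.2.1)(a), $\lambda_x=0$. So some homogeneous invariant $F$ of degree $d>0$ is nonzero at $x$. The function $f(y')=F(y'^{\otimes N}\otimes e)$ is then a $Q$-eigenvector in $R$ of weight $d\psi$, and $f(y_\lambda)\ne0$.

As a $Q$-module,
$$A=R[1/f]=\varinjlim_n R\otimes k_{-nd\psi}.$$
If $\nu$ is dominant for $L$, then $\nu+nd\psi$ is dominant for $H$ when $n$ is large. Therefore, for $i>\operatorname{gfd}R$,
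$$H^i(Q,A\otimes\operatorname{ind}_B^Qk_{-\nu})=H^i(B,A\otimes k_{-\nu})=0 .$$
The modules $\operatorname{ind}_B^Qk_{-\nu}$ are the induced modules of $L$, and they filter $k[L]=\operatorname{ind}_U^Qk$. It follows that $H^i(U,A)=H^i(Q,A\otimes k[L])=0$ for $i>\operatorname{gfd}R$.

As $U$ is unipotent, $A$ has finite injective dimension over $U$, and hence over $\alpha_p$. But evaluation at $y_\lambda$ makes $k$ a direct summand of the $\alpha_p$-module $A$, and $k$ has infinite injective dimension. This is a contradiction. ∎

### 3.5. Nilpotence of cohomology classes

We begin with a general remark about quotient stacks.

**(3.5.1)** *Let $Z$ be an $H$-scheme of finite type, $\mathcal N$ an equivariant line bundle, and $z\in H^j([Z/H],\mathcal N)$. Suppose that for every algebraically closed $k'\supset k$ and every $y\in Z(k')$, the class $z$ restricts to zero on the stabilizer scheme $H_y$. Then some power of $z$ is zero.*

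*Proof.* We use noetherian induction on $H$-stable closed subschemes. If $z^a$ vanishes on the subscheme defined by an ideal $I$, then $z^a$ lifts to $H^{aj}([Z/H],I\otimes\mathcal N^a)$. Taking $I$ to be the nilradical, we reduce to the case where $Z$ is reduced.

Some nonempty open substack $\mathcal U\subset[Z/H]$ is then a gerbe over $\operatorname{Spec}A$, with $A$ a domain [St, Tag 06RC]. Its geometric generic fibre is the classifying stack of some $H_y$. By flat base change, a nonzero element of $A$ kills $z|_{\mathcal U}$. After shrinking $\mathcal U$, we have $z|_{\mathcal U}=0$.

Let $I$ be the ideal of the complement of $\mathcal U$. Then $H^j(\mathcal U,\mathcal N)=\varinjlim\operatorname{Ext}^j(I^n,\mathcal N)$. So for some $n$, the composite of $I^n\to\mathcal O$ with $z:\mathcal O\to\mathcal N[j]$ is zero. By induction, some $z^a$ lifts to $I^n\otimes\mathcal N^a$. Thus $z^{a+1}=0$. ∎

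The last step of the next proof is a weight argument of the kind used by Teleman [Te].

**(3.5.2)** *Let $Y$ be balanced and let $j>0$. Then every class $z\in H^j(H,R_n\otimes\Delta(\nu)^*)$ is nilpotent in $H^*(H,R\otimes k[H/R_uB])$.*

*Proof.* If $n=0$ then $z=0$, so assume $n>0$. Put $Z=Y\times H/B$, and let $\mathcal N$ be the pullback of $\mathcal O(n)\boxtimes\mathcal O(1)$ from $Y\times Y_\nu$. By the vanishing theorems of Serre and Kempf,
$$R\Gamma(Z,\mathcal N^a)=R_{an}\otimes\Delta(a\nu)^*\qquad(a\gg0).$$
By (3.5.1), it therefore suffices to show that $z$ vanishes on the stabilizer $K$ of each geometric point $y=(y_1,b)$ of $Z$. Enlarging $k$, we may assume $y\in Z(k)$.

Fix a strictly dominant weight $\kappa$. Let $e\in\Delta(\nu)$ and $e'\in\Delta(\kappa)$ be highest weight vectors for the Borel subgroup $b$. Put
$$h(\delta)=n\mu(y_1,\delta)+\mu(e,\delta),\qquad r(\delta)=\mu(e',\delta).$$
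For rational $\epsilon>0$, let $\lambda$ maximize $h(\delta)+\epsilon r(\delta)-\frac12|\delta|^2$.

For sufficiently divisible $N$, the function $N(h+\epsilon r)$ is the function $\mu(y,\cdot)$ for the embedding of $Z=Y\times Y_{N(\nu+\epsilon\kappa)}$ with exponents $(Nn,1)$. This embedding is balanced by (3.1.3). So (2.2.1) applies to $h+\epsilon r$, and $K\subset P(\lambda)$ by (3.2.1).

*Step 1: if $\epsilon$ is small, then $h(\lambda)\ge0$.* On a maximal torus containing $\lambda$, the functions $h$ and $r$ are minima over polytopes $\Pi$ and $\Pi'$. These come from a finite list which does not depend on $\epsilon$, so we may treat each pair separately. The cocharacter $\lambda$ is the point of $\Pi+\epsilon\Pi'$ nearest to $0$.

If $0\notin\Pi$, then as $\epsilon\to0$ the number $h(\lambda)$ tends to the squared distance from $0$ to $\Pi$, which is positive.

If $0\in\Pi$, write $\lambda=q+\epsilon q'$ with $q\in\Pi$ and $q'\in\Pi'$. Then $\lambda=O(\epsilon)$, so $q=O(\epsilon)$. The point $q$ lies in the face of $\Pi$ on which $(\cdot,\lambda)$ is least. As $\Pi$ has finitely many faces, this face contains $0$ when $\epsilon$ is small. Hence $h(\lambda)=0$.

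Fix such an $\epsilon$. Let $y_0=\lim_{t\to0}\lambda(t)y$, let $b_0$ be its second coordinate, and let $K_0$ be its stabilizer in $L(\lambda)$.

*Step 2: $K_0$ is diagonalizable.* Since $K_0$ lies in the Borel subgroup $b_0$, it suffices to show that it meets the unipotent radical of $b_0$ trivially. Otherwise the intersection contains $\alpha_p$ or $\mathbf Z/p$. This gives a $p$-element $a$ of $\lambda$-weight $0$.

Let $h_0$, $r_0$ and $e_0'$ be the analogues of $h$, $r$ and $e'$ at $y_0$. As $a$ comes from the unipotent radical of $b_0=P(\lambda_{e'_0})$, we have
$$r_0(\lambda_a)=(\lambda_a,\lambda_{e'_0})\ge\mu(a,\lambda_{e'_0})>0 .$$
Also $h_0(\lambda_a)\ge0$ by (3.1.2) and (3.1.3). On the other hand, (2.2.1)(b) and (c) give
$$h_0(\lambda_a)+\epsilon r_0(\lambda_a)\le(\lambda,\lambda_a)=0 .$$
This contradiction proves Step 2.

*Step 3: $z|_K=0$.* Replace $\lambda$ by an integral positive multiple, and put $c=h(\lambda)\ge0$. The curve $t\mapsto\lambda(t)y$ extends over $t=0$. Since $K\subset P(\lambda)$, so does the family of homomorphisms $g\mapsto\lambda(t)g\lambda(t)^{-1}$ from $K$ to $H$. Together they define a morphism
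$$BK\times[\mathbf A^1/\mathbf G_m]\longrightarrow[Z/H].$$
The pullback of $\mathcal N^{-1}$ is trivialized by $t^{-c}\lambda(t)(y_1^{\otimes n}\otimes e)$. In this trivialization, the pullback of $z$ is
$$z|_K\otimes t^{-c}\in H^j(K,\mathcal N_y)\otimes k[t].$$
If $c>0$, this forces $z|_K=0$. If $c=0$, then $z|_K$ equals its value at $t=0$. That value is pulled back from $H^j(K_0,\mathcal N_{y_0})$, which vanishes by Step 2. ∎

## 4. Main results

### 4.1. Projective $H$-varieties

**Theorem 4.1.1.** *Let $Y\subset\mathbf P(V)$ be a closed $H$-stable subvariety with homogeneous coordinate ring $R$. The following are equivalent.*

(a) *$R$ has finite good filtration dimension.*

(b) *$Y$ is balanced.*

(c) *For every field $K\supset k$ and every $y\in Y(K)$, the instability parabolic of $y$ is defined over $K$.*

(d) *For every semistable $H$-bundle $E$ on a smooth polarized projective variety, every $Y$-line in $V(E)$ has degree at most $0$.*

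(e) *Condition* (d) *holds for bundles on curves.*

*Proof.* We have (b)⇒(c) by (3.2.1) and (c)⇒(d) by (3.2.2). The implication (d)⇒(e) is trivial, and (e)⇒(b) follows from (3.3.1). Also (a)⇒(b) by (3.4.1).

Assume (b). By (2.1.1), the graded commutative algebra
$$H^*(H,R\otimes k[H/R_uB])=\bigoplus_\nu\operatorname{Ext}^*_H(\Delta(\nu),R)$$
has finitely many generators. We may take them homogeneous for the cohomological degree, for the grading of $R$, and for $\nu$. Those of positive cohomological degree are nilpotent by (3.5.2). So the algebra vanishes in large cohomological degrees, and this is (a). ∎

### 4.2. Homomorphisms

Write $Y^G_\nu\subset\mathbf P(\Delta_G(\nu))$ for the flag varieties of $G$. We view them as $H$-varieties through $\rho$.

**Theorem 4.2.1.** *Let $\rho:H\to G$ be a homomorphism of connected semisimple groups over an algebraically closed field of any characteristic $p>0$. The following are equivalent.*

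(a) *$\rho$ preserves good filtrations.*

(b) *$\rho$ preserves semistability of principal bundles on all smooth polarized projective varieties.*

(c) *$\rho$ preserves semistability of principal bundles on all smooth projective curves.*

(d) *$\rho$ preserves semistability of principal Higgs bundles on all smooth polarized projective varieties.*

(e) *For every field $K\supset k$, every dominant $\nu$ and every $y\in Y^G_\nu(K)$, the instability parabolic of $y$ in $H$ is defined over $K$.*

(f) *For each optimal pair $(v,\gamma)$ of $H$, either $\rho\circ\gamma$ is trivial or $(d\rho(v),\rho\circ\gamma)$ is an optimal pair of $G$.*

*Proof.* We compare each condition with the following one:
$$(*)\qquad\text{every }Y^G_\nu\text{ is a balanced }H\text{-variety.}$$
Conditions (b), (c) and (e) are equivalent to $(*)$ by Theorem 4.1.1. We have $(*)$⇒(d) by (3.2.2), and (d)⇒(b) by taking the Higgs field to be zero.

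If (a) holds, then the homogeneous coordinate ring of each $Y^G_\nu$ has a good filtration over $H$. So $(*)$ holds by (3.4.1).

Conversely, assume $(*)$, and let $B_G$ be a Borel subgroup of $G$. Apply (2.1.1) to the algebra
$$k[G/R_uB_G]\otimes k[H/R_uB].$$
Each homogeneous piece $\Delta_G(\nu)^*$ of the first factor is the degree one part of the coordinate ring of $Y^G_\nu$. So (3.5.2) shows that the homogeneous generators of positive cohomological degree are nilpotent. Hence there is one constant $c$ such that every induced $G$-module has good filtration dimension at most $c$ over $H$.

Let $M$ be an induced $G$-module. Each $M^{\otimes n}$ has a good filtration over $G$, so it too has good filtration dimension at most $c$ over $H$. By (2.4.1), $M$ has a good filtration over $H$. This proves (a).

The implication (f)⇒$(*)$ follows from (3.1.3), applied to $G$.

Finally, assume $(*)$, and let $(v,\gamma)$ be an optimal pair of weight $m$. Put $v'=d\rho(v)$ and $\gamma'=\rho\circ\gamma$. Let $q$ be a cocharacter of $G$ which commutes with $\gamma'$ and satisfies $v'\in\operatorname{Lie}P(q)$. A positive multiple of $q$ equals $\lambda_y$, computed in $G$, for some $y\in Y^G_\nu$. This $y$ is killed by $v'$ and has $\gamma'$-weight $(\lambda_y,\gamma')$. Therefore
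$$(q,\gamma')\ge0 .$$

If $v'=0$, the choice $q=-\gamma'$ gives $\gamma'=0$. Otherwise, choose $\lambda_{v'}$ commuting with $\gamma'$. By (2.2.1)(b), $(\lambda_{v'},\gamma')=m$. Put $\lambda=m\lambda_{v'}/|\lambda_{v'}|^2$. Then $\mu(v',\lambda)=m$ and $(\lambda,\gamma')=|\lambda|^2$.

The cocharacter $q=\lambda-\gamma'$ has $\mu(v',q)=0$, so $v'\in\operatorname{Lie}P(q)$. Hence
$$0\le(\lambda-\gamma',\gamma')=-|\lambda-\gamma'|^2 .$$
Thus $\gamma'=\lambda$, and (f) holds. ∎

**Remark 4.2.2.** When (f) fails for a pair $(v,\gamma)$, the bundle $E(v,\gamma)$ of §3.3 is an explicit semistable $H$-bundle whose associated $G$-bundle is unstable. In the other direction, each Donkin pair of semisimple groups in [Br], [vdK], [HM], [AH] or [FS] now gives a semistability theorem, in the same characteristics.

### 4.3. Good characteristic

A homomorphism $\phi:\mathrm{SL}_2\to H$ is *optimal* if its restriction to the diagonal torus is a cocharacter associated with the nilpotent element $d\phi\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. We count the trivial homomorphism as optimal.

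Suppose that $p$ is good for $H$. We use the following results.

1. If $v\ne0$ and $v^{[p]}=0$, then $(v,\gamma)$ is an optimal pair exactly when $\gamma$ is an integral positive multiple of a cocharacter associated with $v$; see [Pr] and [M1, §3].
2. Each such $v$, together with its associated cocharacter, comes from an optimal homomorphism; see [M2] and [HM, §2.5].
3. A nilpotent $v$ has $v^{[p]}=0$ exactly when the weights of its associated cocharacter on $\mathfrak h$ are less than $2p$; see [M2, Prop. 24].
4. A homomorphism $\mathrm{SL}_2\to\mathrm{SL}(V)$ is optimal exactly when its weights on $V$ are less than $p$; see [HM, §§3.4, 4.1].
5. If $p$ is very good for $G$, a homomorphism $\mathrm{SL}_2\to G$ is optimal exactly when its weights on $\operatorname{Lie}(G)$ are at most $2p-2$; see [M2, §8].

The *height* $\operatorname{ht}(V)$ of an $H$-module is the maximum of $\sum_{\alpha>0}\langle\nu,\alpha^\vee\rangle$ over its weights $\nu$.

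**Theorem 4.3.1.** *Suppose that $p$ is good for $H$ and for $G$. Then $\rho$ preserves semistability if and only if $\rho\circ\phi$ is optimal for every optimal $\phi:\mathrm{SL}_2\to H$. In particular:*

(a) *A representation $H\to\mathrm{SL}(V)$ preserves semistability if and only if every optimal $\phi$ has all its weights on $V$ less than $p$.*

(b) *If $p$ is very good for $G$, then $\rho$ preserves semistability if and only if every optimal $\phi$ has all its weights on $\operatorname{Lie}(G)$ at most $2p-2$.*

(c) *If $p$ is at least the Coxeter number of each simple factor of $H$, then these conditions read $\operatorname{ht}(V)<p$ and $\operatorname{ht}(\operatorname{Lie}G)\le2p-2$, respectively.*

*Proof.* By facts 1 and 2, the stated condition on $\phi$ is condition (f) of Theorem 4.2.1. Parts (a) and (b) then follow from facts 4 and 5.

In (c), a regular nilpotent element has zero $p$-th power, by fact 3. Its associated cocharacter is $\gamma_0=\sum_{\alpha>0}\alpha^\vee$. Every associated cocharacter is conjugate to a dominant $\gamma$ with $\langle\alpha,\gamma\rangle\le2$ for each simple root $\alpha$. Then $\gamma_0-\gamma$ is dominant, so $\langle\nu,\gamma\rangle\le\langle\nu,\gamma_0\rangle$ for each dominant $\nu$. Thus the largest weight of an optimal $\phi$ on a given module is the height of that module. ∎

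Part (c) contains the theorem of [IMP] together with its converse. Taking $H=\mathrm{SL}_2$, we see that in good characteristic every optimal homomorphism $\mathrm{SL}_2\to G$ preserves both semistability and good filtrations. So the additional bounds on $p$ in [HM, §§4.1, 4.2] can be dropped.

**Remark 4.3.2.** Below the Coxeter number, low height is no longer necessary, and the answer need not be monotone in $p$. Let $H$ have type $G_2$, and let $p\ge5$. For the four nonzero nilpotent classes, the largest weights of the associated cocharacters on $\mathfrak h$ are $2$, $3$, $4$ and $10$. By fact 3, the last class comes from an optimal homomorphism exactly when $p\ge7$. Theorem 4.3.1(a) therefore shows that the adjoint vector bundle of every semistable $G_2$-bundle is semistable for $p=5$ and for $p\ge11$, and that this fails for $p=7$.

## References

[AH] P. Achar, W. Hardesty, *Nilpotent centralizers and good filtrations*, arXiv:2106.04374.

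[BP] V. Balaji, A. J. Parameswaran, *Tensor product theorem for Hitchin pairs – an algebraic approach*, Ann. Inst. Fourier 61 (2011).

[BLV] M. Brion, D. Luna, Th. Vust, *Espaces homogènes sphériques*, Invent. Math. 84 (1986).

[Br] J. Brundan, *Dense orbits and double cosets*, in: Algebraic groups and their representations, Kluwer, 1998.

[CH] F. Coiai, Y. Holla, *Extension of structure groups of principal bundles in positive characteristic*, J. reine angew. Math. 595 (2006).

[Co] K. Coulembier, *Tensor ideals, Deligne categories and invariant theory*, Selecta Math. 24 (2018).

[Do] S. Donkin, *Rational representations of algebraic groups*, Lecture Notes in Math. 1140, Springer, 1985.

[FS] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.

[GKP] N. Geer, J. Kujawa, B. Patureau-Mirand, *M-traces in (non-unimodular) pivotal categories*, Algebr. Represent. Theory 25 (2022).

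[GM] S. Gurjar, V. Mehta, *Rationality of the instability parabolic and related results*, arXiv:1111.2799.

[HM] C. Hague, G. McNinch, *Some good-filtration subgroups of simple algebraic groups*, arXiv:1205.1719.

[HL] D. Halpern-Leistner, *On the structure of instability in moduli theory*, arXiv:1411.0627.

[He] W. Hesselink, *Uniform instability in reductive groups*, J. reine angew. Math. 303/304 (1978).

[IMP] S. Ilangovan, V. B. Mehta, A. J. Parameswaran, *Semistability and semisimplicity in representations of low height in positive characteristic*, in: A tribute to C. S. Seshadri, Birkhäuser, 2003.

[Ja] J. C. Jantzen, *Representations of algebraic groups*, 2nd ed., Amer. Math. Soc., 2003.

[JLR] E. Jovinelly, B. Lehmann, E. Riedl, *Slope stability for normal varieties*, arXiv:2611.24732.

[vdK] W. van der Kallen, *Steinberg modules and Donkin pairs*, Transform. Groups 6 (2001).

[Ke] G. Kempf, *Instability in invariant theory*, Ann. of Math. 108 (1978).

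[Ma] O. Mathieu, *Filtrations of $G$-modules*, Ann. Sci. École Norm. Sup. 23 (1990).

[M1] G. McNinch, *Nilpotent orbits over ground fields of good characteristic*, Math. Ann. 329 (2004).

[M2] G. McNinch, *Optimal SL(2)-homomorphisms*, Comment. Math. Helv. 80 (2005).

[Ne] L. Ness, *A stratification of the null cone via the moment map*, Amer. J. Math. 106 (1984).

[Pr] A. Premet, *Nilpotent orbits in good characteristic and the Kempf–Rousseau theory*, J. Algebra 260 (2003).

[RR] S. Ramanan, A. Ramanathan, *Some remarks on the instability flag*, Tôhoku Math. J. 36 (1984).

[Ra] M. Raynaud, *Contre-exemple au "vanishing theorem" en caractéristique $p>0$*, in: C. P. Ramanujam – a tribute, Springer, 1978.

[St] The Stacks Project.

[Ta] H. Tango, *On the behavior of extensions of vector bundles under the Frobenius map*, Nagoya Math. J. 48 (1972).

[Te] C. Teleman, *The quantization conjecture revisited*, Ann. of Math. 152 (2000).

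[TvdK] A. Touzé, W. van der Kallen, *Bifunctor cohomology and cohomological finite generation for reductive groups*, Duke Math. J. 151 (2010).
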